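\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,longtable,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{\mathbb{S}ec}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Segre-Veronese varieties with factors of equal dimension]{On the classification of defective Segre-Veronese varieties with factors of equal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the secant defective Segre-Veronese embeddings of $(\PP^n)^r$ for all $n$, all $r\geq 3$ and all multidegrees. For $n\geq 2$ there are exactly two. We deduce the generic rank of the corresponding partially symmetric tensors, and identifiability in all subgeneric ranks but at most one.
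\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X\subseteq\PP(V)$ be an irreducible non-degenerate complex variety, and set $N(X)=\dim V$, $e(X)=\dim X+1$. The spans of $h$ points of $X$ sweep out a dense subset of the \textit{$h$-secant variety} $\Sec_h(X)$, whose dimension is at most $\min\{he(X),N(X)\}-1$. One calls $X$ \textit{$h$-defective} if this value is not attained, and \textit{defective} if this happens for some $h$. The model result on defectiveness is the classification of defective Veronese varieties by J. Alexander and A. Hirschowitz \cite{AH95}, which gives the rank of a general symmetric tensor.

The dimension of secant varieties also governs the uniqueness of tensor decompositions. The variety $X$ is \textit{$h$-identifiable} if a general point of $\Sec_h(X)$ belongs to just one $h$-secant $(h-1)$-plane. By \cite{MM24}, under mild hypotheses this holds as soon as $X$ is not $(h+1)$-defective.

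Partially symmetric tensors of rank one are parametrized by Segre-Veronese varieties. For these, A. Laface, A. Massarenti and R. Rischter \cite{LMR22} proved non defectiveness for $h$ up to an explicit fraction of $N/e$. Then A. Taveira Blomenhofer and A. Casarotti \cite{BC23} confined the defective values of $h$ to an interval of radius about $e$ around $N/e$. The values inside this interval are the difficult ones. They have been settled for products of lines \cite{CGG11}, \cite{LP13}, when all the degrees are at least three \cite{GO22}, \cite{ABGO24}, and when the two largest factors have degree at least three and the others at least two \cite{Ba24}. In the presence of factors of degree one much less is known, even if the factors have the same dimension. T. Lickteig \cite{Li85} treated the Segre variety $(\PP^n)^3$ and H. Abo \cite{Ab10} treated $(\PP^n)^2$ in bidegree $(1,2)$, while for the Segre varieties $(\PP^n)^r$ with $r\geq 4$ the induction of \cite{AOP09} in general misses some values of $h$.

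Denote by $SV^n_{d_1,\dots,d_r}$ the embedding of $(\PP^n)^r$ by $\mathcal{O}(d_1,\dots,d_r)$, where $1\leq d_1\leq\dots\leq d_r$. It is the variety of rank one tensors in $\Sym^{d_1}\CC^{n+1}\otimes\dots\otimes\Sym^{d_r}\CC^{n+1}$. The following statement collects Theorem \ref{class} and Corollary \ref{ident}.

\begin{thm}\label{main}
Let $r\geq 3$. Then $SV^n_{d_1,\dots,d_r}$ is defective if and only if
\begin{itemize}
\item[-] $n=1$ and the multidegree is $(1,1,2k)$, $(2,2,2)$ or $(1,1,1,1)$, or
\item[-] $n=2$ and the multidegree is $(1,1,1)$ or $(1,1,2)$.
\end{itemize}
In all other cases the generic rank is
$$\left\lceil\frac{1}{rn+1}\prod_{i=1}^r\binom{n+d_i}{n}\right\rceil$$
and $SV^n_{d_1,\dots,d_r}$ is $h$-identifiable whenever $(h+1)(rn+1)\leq\prod_{i=1}^r\binom{n+d_i}{n}$.
\end{thm}

The exceptions were known, as was the case $n=1$. For factors of equal dimension Theorem \ref{main} proves the conjecture of \cite{AOP09} on Segre varieties. It also answers for them the question in \cite{ABGO24} of whether a defective Segre-Veronese variety with five or more factors must be unbalanced. We do not obtain the classification for factors of different dimensions, nor for $r=2$.

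Our main tool is a version of the differential Horace method of \cite{AH95}, \cite{AB13} that works for factors of degree one. We restrict to a hyperplane in \textit{two} such factors at once, and the residual variety is again a Segre product. This leads to Theorem \ref{products}, in which the other factor is an arbitrary non defective variety. In total degree four we use a different degeneration. The proof quotes some machine verified tables of \cite{LMR22}, and requires no further computer calculation.

\subsection*{Organization of the paper}
Section \ref{sec:deg} contains the degenerations, and in Section \ref{sec:prod} we turn them into criteria for non defectiveness of products. Section \ref{sec:four} is devoted to the multidegrees $(1,1,2)$ and $(1,1,1,1)$. The proof of Theorem \ref{main} is completed in Section \ref{sec:class}.

\section{Degenerations of tangent spaces}\label{sec:deg}
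All tangent spaces are affine, so they are subspaces of $V$ of dimension $e(X)$, and all products carry the Segre embedding. By Terracini's lemma $X$ is not $h$-defective if and only if $h$ general tangent spaces span a space of dimension $\min\{he,N\}$. To show that $X$ is not defective it is enough to consider the \textit{critical values} $h=\lfloor N/e\rfloor,\lceil N/e\rceil$. We denote by $\eta(X)$ the largest number of general tangent spaces that are independent, and by $\gamma(X)$ the least number that span $V$.

Two elementary facts will be used throughout. First, if $S\subseteq V$ is a subspace and $Z$ is irreducible, then $t$ general points of $Z$ increase the dimension of $S$ by $\min\{t,\dim(S+\langle Z\rangle)/S\}$. Second, suppose that a limit of spans of tangent spaces contains a graded subspace $\bigoplus S_j\subseteq\bigoplus V_j=V$, depending on a parameter in an irreducible variety. Then the dimension of the general span is at least the sum of the generic dimensions of the $S_j$. Each of these may be estimated by a different specialization.

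The next lemma is the argument of \cite{Ad88} and \cite{BC23}, with the constant that we need.

\begin{Lemma}\label{BC}
If $X$ is a Segre-Veronese variety then
$$\eta(X)\geq\frac{N(X)}{e(X)}-\frac{\dim X}{2},\qquad \gamma(X)\leq\frac{N(X)}{e(X)}+\frac{\dim X}{2}.$$
\end{Lemma}
\begin{proof}
Let $S_j$ be the span of $j$ general tangent spaces. The sequence $a_j=\dim S_{j+1}-\dim S_j$ is non-increasing. Assume $a_j=a_{j+1}<e$. For a further general tangent space $T$ we get $T\cap S_j=T\cap S_{j+1}\neq 0$. Exchanging the points one at a time we see that $T\cap S_j$ does not depend on the $j$ general points. Hence the general spaces $S_j$ have a non-zero common subspace. The largest one is a submodule of the irreducible representation $V$, so $S_j=V$ and $a_j=0$. Thus each of $1,\dots,e-1$ occurs at most once among the $a_j$, and $\gamma e-\binom e2\leq N\leq\eta e+\binom e2$.
\end{proof}

From now on $Y\subseteq\PP(V_Y)$ is an irreducible non-degenerate variety, and we write
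$$y=\dim Y,\qquad f=y+1,\qquad M=N(Y).$$
The following splitting is standard, see \cite{AOP09}, \cite{BCC11}.

\begin{Lemma}\label{slices}
Let $s=\kappa_0+\dots+\kappa_u$ with $0\leq\kappa_j\leq\eta(Y)$. Then $s$ general tangent spaces of $\PP^u\times Y$ span a space of dimension at least $\sum_j\min\{M,\kappa_jy+s\}$. In particular they are independent if
\begin{equation}\label{eq:slices}
\kappa:=\left\lceil\frac{s}{u+1}\right\rceil\leq\eta(Y)\qquad\text{and}\qquad\kappa y+s\leq M.
\end{equation}
The second inequality holds if $s(f+u)+uy\leq(u+1)M$, and it implies the first one if $Y$ is not defective.
\end{Lemma}
\begin{proof}
Let $w_0,\dots,w_u$ be a basis of $\CC^{u+1}$ and take $\kappa_j$ points of the form $w_j\otimes x$. The tangent space at such a point is $w_j\otimes T_xY+\CC^{u+1}\otimes x$. So the \textit{slice} $w_j\otimes V_Y$ receives $\kappa_j$ general tangent spaces and $s-\kappa_j$ general points of $Y$. The last assertions follow from $(u+1)\kappa\leq s+u$ and $\kappa\leq s$.
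\end{proof}

Now let $X=Y\times Q_m$ and $X_0=Y\times Q_{m-1}$, where $m\geq1$ and we are in one of the following cases.
\begin{itemize}
\item[(V)] $Q_m=SV^m_d$ with $d\geq 2$. We set $c=1$, $R=Y\times SV^m_{d-1}$ and $H=Y\times SV^{m-1}_{d-1}\subset R$.
\item[(S)] $Q_m=\PP(U_1\oplus\CC)\times\PP(U_2\oplus\CC)$ with $\dim U_i=m$. We set $c=2$, $U=U_1\oplus U_2$, $R=Y\times\PP(U\oplus\CC)$ and $H=Y\times\PP(U)\subset R$.
\end{itemize}
In both cases $c$ is the codimension of $X_0$, and the projection from $V_0=\langle X_0\rangle$ maps $X$ birationally onto $R$. We identify $V'=\langle R\rangle$ with the span of the monomials outside $V_0$, so that $V=V_0\oplus V'$.

\begin{Lemma}\label{horace}
The span of $t+\varepsilon+v$ general tangent spaces of $X$ has dimension at least $\dim S_0+\dim S'$, where
\begin{itemize}
\item[-] $S_0\subseteq V_0$ is spanned by $t$ general tangent spaces and $\varepsilon$ general points of $X_0$;
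\item[-] $S'\subseteq V'$ is spanned by $v$ general tangent spaces of $R$, $\varepsilon$ general tangent spaces of $H$, and $ct$ further vectors. In case {\rm(V)} these are $t$ general points of $H$. In case {\rm(S)} they are $t$ pairs $x\otimes w_1$, $x\otimes w_2$ with $x\in Y$, $w_1\in U_1$, $w_2\in U_2$ general.
\end{itemize}
\end{Lemma}
\begin{proof}
Expanding $(w+\lambda w_0)^d$ in case (V), and $(w_1,\lambda)\otimes(w_2,\lambda)$ with $w=(w_1,w_2)$ in case (S), we parametrize the cone over $X$ by
$$p=x\otimes\big(q_0(w)+\lambda q_1(w)+\lambda^2q_2(w)+\cdots\big).$$
Here $x\otimes q_0(w)$ parametrizes the cone over $X_0$, $x\otimes q_1(w)$ parametrizes the cone over $H$, and all the terms but the first lie in $V'$. We apply the automorphism of $V$ that is the identity on $V'$ and multiplication by $\tau^3$ on $V_0$, and let $\tau$ tend to zero.

For $v$ of the points take $\lambda=1$. Their tangent spaces tend to general tangent spaces of $R$.

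For $\varepsilon$ of the points take $\lambda=\tau^2$. The first three terms of $p$ have then order $3,2,4$ in $\tau$. The derivatives in $x$ and $w$ yield in the limit the tangent space of $H$ at $x\otimes q_1(w)$. The vector $p-\lambda\,\partial p/\partial\lambda$ has no term in $q_1$, so it yields $x\otimes q_0(w)$.

For $t$ of the points take $\lambda=\tau^4$. Now the derivatives in $x$ and $w$ yield the tangent space of $X_0$. In case (V) the derivative in $\lambda$ yields $x\otimes q_1(w)$. In case (S) the tangent vectors $x\otimes(w_1,\lambda)\otimes(0,1)$ and $x\otimes(0,1)\otimes(w_2,\lambda)$ yield the required pair.
\end{proof}

Case (V) is the differential Horace lemma, obtained here from a choice of weights in the spirit of \cite{Dr08} and \cite{LMR22}.

\section{Non defectiveness of products}\label{sec:prod}
We begin with the \textit{quadratic cases}: (V) with $d=2$, and (S). Set $u=cm$. Then $R=Y\times\PP^u$, $e=e(X)=f+u$ and $N=N(X)=N(X_0)+(u+1)M$.

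\begin{Proposition}\label{step}
In the quadratic cases let $t\leq\eta(X_0)$, $\sigma=N(X_0)-t(e-c)$, $s\geq\gamma\geq\gamma(Y)$ and $h=t+s$. Assume that
\begin{enumerate}[{\rm(a)}]
\item $s$ satisfies \eqref{eq:slices};
\item $\sigma\leq s-\gamma+\max\{0,N-he\}$;
\item in case {\rm(S)}, $\lfloor(s-\gamma)/u\rfloor\,y+h\geq M$.
\end{enumerate}
Then $X$ is not $h$-defective.
\end{Proposition}
\begin{proof}
Apply Lemma \ref{horace} with $\varepsilon=\min\{\sigma,s-\gamma\}$ and $v=s-\varepsilon$. Then $\dim S_0=t(e-c)+\varepsilon$. Let $S\subseteq S'$ be the span of the tangent spaces of $R$ and $H$, and let $P=V'/S$. Choose the basis in Lemma \ref{slices} so that $\langle H\rangle$ is the sum of the slices $1,\dots,u$.

Since $v\geq\gamma\geq\kappa$, we may put $\kappa$ of the points of $R$ in slice $0$, and at most $\kappa$ of the remaining points in each of the other slices. By (a) the $s$ spaces are then independent, so $\dim S=se-\varepsilon$. Moreover, modulo $\langle H\rangle$ the tangent spaces of $R$ become $v\geq\gamma(Y)$ general tangent spaces of $Y$. Hence $\langle H\rangle$ surjects onto $P$.

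We claim that the $ct$ further vectors span a subspace of $P$ of dimension $\min\{ct,\dim P\}$. In case (V) this is now clear. In case (S) fix general $x_1,\dots,x_t\in Y$, and let $L_{ij}$ be the image of $x_i\otimes U_j$ in $P$. By Rado's theorem \cite{Ra42}, general vectors taken one from each $L_{ij}$ span a space of dimension
$$\min_J\Big(\dim\sum_{(i,j)\in J}L_{ij}+2t-|J|\Big),\qquad J\subseteq\{1,\dots,t\}\times\{1,2\}.$$
This function of $J$ is submodular, so it has a largest minimizer. It is also invariant under permutations of the $x_i$. Therefore it is enough to consider $J=\{1,\dots,t\}\times I$ with $I\subseteq\{1,2\}$.

For $I=\emptyset$ the value is $2t$. The images of $V_Y\otimes U_1$ and $V_Y\otimes U_2$ span $P$, and by symmetry they have the same dimension. So for $|I|=1$ the value is at least $t+\min\{t,\frac12\dim P\}\geq\min\{2t,\dim P\}$. For $I=\{1,2\}$ we use another specialization. Put $\gamma$ points of $R$ in slice $0$, and at least $\lfloor(s-\gamma)/u\rfloor$ of the remaining points in every other slice; this number does not exceed $\kappa$. Each $x_i\otimes U$ adds a general point to each of the slices $1,\dots,u$. By (c) all the slices are filled, so the value is $\dim P$. The claim follows.

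We have shown that $\dim S'=\min\{(u+1)M,\ se-\varepsilon+ct\}$. Note that
\begin{equation}\label{eq:s}
se=(u+1)M-ct+\sigma+(he-N).
\end{equation}
If $\varepsilon=\sigma$ then $\dim S_0+\dim S'=\min\{N,he\}$. If $\varepsilon<\sigma$ then (b) gives $\sigma-\varepsilon\leq N-he$. By \eqref{eq:s} this means $se-\varepsilon+ct\leq(u+1)M$, and so $\dim S_0+\dim S'=he$.
\end{proof}

When $h$ is a critical value we have $|he-N|<e$, and \eqref{eq:s} gives convenient sufficient conditions. Consider the inequalities
\begin{align}
ct&\geq\sigma+uy+e,\tag{I}\\
(u+1)M-ct&\geq(e-1)\sigma+e\gamma,\tag{II}\\
(u-2)t&\geq s+(u+1)y+e.\tag{III}
\end{align}
From (I) we get $se+uy\leq(u+1)M$, and hence the second inequality in \eqref{eq:slices}. If $he\leq N$ the term $e$ in (I) may be omitted. From (II) we get $s\geq\sigma+\gamma$, and hence (b). Finally, if $c=2$ and $\gamma=\lceil M/f\rceil$ then (III) implies (c). Indeed $\gamma y\leq M+y$, so
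$$(s-\gamma-u)y+uh=se-s-\gamma y-uy+ut\geq uM+(u-2)t-s-(u+1)y-e.$$

\begin{thm}\label{products}
Let $Y\subseteq\PP^{M-1}$ be a non defective variety of dimension $y$. The following products are not defective:
\begin{enumerate}[{\rm(i)}]
\item $Y\times SV^m_2$, if $2\leq m\leq y/2$ and $M\geq2(y+1)^2$;
\item $Y\times\PP^2\times\PP^2$, if $y\geq2$ and $M\geq2(y+3)^2$;
\item $Y\times\PP^m\times\PP^m$, if $3\leq m\leq y$ and $M\geq(y+1)^2+80$.
\end{enumerate}
\end{thm}
\begin{proof}
We take $\gamma=\lceil M/f\rceil\leq(M+y)/f$ and verify (I), (II) and, in case (S), (III).

(i) Here $f\geq5$. We argue by induction on $m$, with $t=\lfloor N(X_0)/(e-1)\rfloor$ and $\sigma\leq e-2$. For $m=1$ we only need $h=\lfloor N/e\rfloor$. In this case $t\geq2f\geq\sigma+y$, and (II) follows from $M(1-2/f)\geq f^2$.

Let $m\geq2$. Since $e-1\leq\frac32y$ we have
$$t>\tfrac23m(m+1)(f+1)-1\geq(m+2)f+m-2=(e-2)+my+e,$$
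which gives (I). Furthermore $t\leq\frac16(m+1)M$ and $e\gamma\leq\frac32M+e$, so (II) follows from $\big(\frac56(m+1)-\frac32\big)M\geq e^2$. For $m=2$ this holds because $2f^2\geq(f+2)^2$, and for $m\geq3$ because $e\leq\frac32f$.

In case (S) we start the induction from the following bound. Let $j\geq1$ and $q=\lfloor(j+1)M/(f+2j)\rfloor$, and assume $(j+1)M\geq y(f+2j)$. Then $q(f+j)+jy\leq(j+1)M$, so Lemma \ref{slices} gives $\eta(Y\times\PP^j)\geq q$. A second application of the lemma gives
\begin{equation}\label{eq:start}
\eta(Y\times\PP^j\times\PP^j)\geq(j+1)q.
\end{equation}

(ii) Take for $t$ the bound \eqref{eq:start} with $j=1$. Then $e=f+4$, $\sigma\leq2(f+1)$ and $t\geq4M/(f+2)-2\geq8f+14$, and (I) holds. For (II) it is enough to note that, since $f\geq3$,
$$M\Big(4-\frac{8}{f+2}-\frac4f\Big)\geq\frac{32}{15}(f+2)^2\geq2(f+1)(f+3)+\frac{(f+4)y}{f}.$$
By (I) we have $s\leq5M/e$. Hence $2t-s\geq3M/(f+2)-4\geq6f+8$, and (III) holds.

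(iii) We argue by induction on $m$. For $m=3$ take for $t$ the bound \eqref{eq:start} with $j=2$, so that $\sigma\leq3(e-3)$. For $m\geq4$ take $t=\lfloor N(X_0)/(e-2)\rfloor$, so that $\sigma\leq e-3$. In both cases $t\geq m^2M/e-3$. Inequality (I) follows from
$$\frac{e(2e+mf)}{m^2}\leq\Big(\frac f3+2\Big)\Big(\frac{5f}3+4\Big)\leq f^2+80\leq M.$$
It gives $2t\geq uy+e$, $t\geq y$ and $s\leq(2m+1)M/e\leq t$. Since $u-2\geq4$, (III) holds.

For $m=3$, (II) follows from $(f^2+80)\big(6-\frac{18}{f+4}-\frac6f\big)\geq3f^2+25f+51$, that is from
$$3f^2-49f+501\geq\frac{1728}{f+4}+\frac{480}{f}.$$
For $f=4$ this reads $353\geq336$. For $f\geq5$ the left hand side exceeds $300$ and the right hand side is at most $288$. For $m\geq4$, (II) follows from $2mM\big(1-\frac{m}{e-2}-\frac1f\big)\geq e^2$. The factor in brackets is at least $\frac25$. Moreover $e^2/m$ is convex in $m\in[4,f]$, so it is at most $\max\{\frac14(f+8)^2,9f\}\leq\frac45M$.
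\end{proof}

\begin{Proposition}\label{222}
If $SV^2_{2,2,2}$ is not defective then $SV^n_{2,2,2}$ is not defective for any $n\geq2$.
\end{Proposition}
\begin{proof}
We raise the dimensions of the three factors from $m-1$ to $m$, one at a time, by Proposition \ref{step}. Thus $Y$ is a product of two quadratic Veronese varieties with $2m-2\leq y\leq2m$, and we bound $\eta(Y)$ and $\gamma(Y)$ by Lemma \ref{BC}. For $m=3$ the three steps have
$$(M,y,\gamma,t,h)=(36,4,9,30,45),\quad(60,5,12,45,66),\quad(100,6,17,66,100).$$
Here $\sigma=6,0,6$ and $\kappa=4,6,9$, so (a) and (b) hold.

Let $m\geq4$ and $\mu=\binom{m+1}2$. Take $t=\lfloor\mu M/(e-1)\rfloor$. We have $M\geq\mu^2$ and $3m-1\leq e\leq3m+1$. Then (I) follows from $\mu^3/(3m)-1\geq2m^2+6m$. Since $t\leq\frac15(m+1)M$ and $e\gamma\leq\frac{11}7M+m(3m+1)$, (II) follows from $\frac{17}7\mu^2\geq12m^2$. Finally $y\geq6$ and $M\geq\frac1{64}(y+1)(y+3)^2(y+5)$, so
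$$\frac Mf-\frac Me\geq\frac{4M}{13f}\geq\frac y2+1.$$
Therefore $\kappa<M/e+1\leq\eta(Y)$.
\end{proof}

We now turn to factors of degree at least three.

\begin{Proposition}\label{cubic}
Let $Y$ be a Segre-Veronese variety of dimension at least $2n$, and let $X=Y\times SV^n_d$ with $n\geq2$, $d\geq3$. If $Y\times SV^n_{d-2}$ is not defective and
$$M\binom{n+d-2}{d-1}\geq\frac57\,e(X)^3$$
then $X$ is not defective.
\end{Proposition}
\begin{proof}
We are in case (V) with $m=n$ and $e=e(X)\geq7$. Set $X_2=Y\times SV^n_{d-2}$, $N_0=N(X_0)$, $N_1=N(H)$ and $N_2=N(X_2)$. Then $N=N_0+N_1+N_2$, $N_1\geq\frac57e^3$ and
$$N_1\leq N_0=\tfrac{n+d-1}{d}N_1\leq\tfrac{e+5}9N_1.$$
Let $h$ be a critical value. Choose the integer $t$ so that $v=h-N_0+t(e-2)$ satisfies $0\leq v-\lceil N_2/e\rceil\leq e-3$, and put
$$\varepsilon=N_0-t(e-1),\qquad v_2=\lfloor N_2/e\rfloor-1,\qquad p=v-v_2.$$
Then $h=t+\varepsilon+v$ and $1\leq p\leq e-1$. Moreover
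\begin{equation}\label{eq:N1}
N_1=t+(e-1)(\varepsilon+p)+E,\qquad E=(N-he)+p-(N_2-v_2e)\geq3-3e.
\end{equation}
It follows that $N_1'=t+(e-1)\varepsilon$ lies between $N_1-e^2$ and $N_1+2e$. Hence
\begin{align*}
\varepsilon&=\frac{(e-1)N_1'-N_0}{e(e-2)}\geq\frac{8N_1}{9e}-e-2\geq\binom{e-1}2,\\
t&=\frac{(e-1)N_0-N_1'}{e(e-2)}\geq\frac{N_1}e-1\geq\binom{e-1}2+3e-3.
\end{align*}
By Lemma \ref{BC} and \eqref{eq:N1} we get $t\leq\eta(X_0)$ and $\varepsilon+p\leq\eta(H)$. In particular $S_0=V_0$ in Lemma \ref{horace}.

Let $S$ be the span of the $v$ tangent spaces of $R$ and the $\varepsilon$ tangent spaces of $H$. The projection from $\langle H\rangle$ maps $R$ onto $X_2$, and $v\geq\gamma(X_2)$. So $S+\langle H\rangle=V'$ and $\dim S'=\min\{\dim V',\dim S+t\}$. It remains to show that these $v+\varepsilon$ spaces are independent.

Specialize $p$ of the $v$ points to general points of $H$. Inside $\langle H\rangle$ we obtain $\varepsilon+p$ general tangent spaces of $H$, which are independent. Modulo $\langle H\rangle$ we obtain $v_2$ general tangent spaces of $X_2$ and $p$ general points of $H_2=Y\times SV^{n-1}_{d-2}$. Now $v_2+1$ general tangent spaces of $X_2$ are independent, and by homogeneity the last one may be taken at a point of $H_2$. Thus $\langle H_2\rangle$ has dimension at least $e-1\geq p$ modulo the first $v_2$, and the $p$ points are independent modulo these spaces.
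\end{proof}

\section{Total degree four}\label{sec:four}
Let $a=n+1$. In this section $Q$ is either $SV^n_2$, in which case $c=1$ and $F(k)=\binom{k+1}2$, or $SV^n_{1,1}$, in which case $c=2$ and $F(k)=k^2$. We set
$$Y=\PP^n\times Q,\qquad X=\PP^n\times Y,$$
so that $y=(c+1)n$, $M=aF(a)$, $e=y+a$ and $N=aM$. In Lemma \ref{slices} some slices of $X$ are usually overfull while others are not full. We will move vectors from one slice to another by letting tangent spaces meet in the limit, much as is done with deg\-en\-er\-ate conics in \cite{HH82}.

Take $k\leq a$ general points $q_i=v_i^2$, respectively $q_i=v_i\otimes v_i'$, of $Q$. Their \textit{mixed products} are the $F(k)-k$ vectors $v_iv_j$, respectively $v_i\otimes v_j'$, with $i\neq j$. Together with the $q_i$ they span a space of dimension $F(k)$, which we call a \textit{block}. Each mixed product lies in two of the spaces $T_{q_i}Q$, and $\sum T_{q_i}Q$ has dimension $k(cn+1)-(F(k)-k)$ and codimension $F(a-k)$. The projection from this sum maps $Q$ to the same kind of variety with $a-k$ in place of $a$. So the blocks of further general sets, with at most $a-k$ points in total, are independent modulo it.

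\begin{Definition}
A \textit{plan} assigns to each of $h$ points a colour $\alpha\in\{1,\dots,a\}$, and selects disjoint groups of the following kinds.
\begin{itemize}
\item[-] A \textit{cluster} consists of $k\in\{2,3\}$ points of one colour, its \textit{source}. It has a different \textit{target} colour and \textit{weight} $F(k)-k$.
\item[-] A \textit{twisted triple}, allowed only if $c=2$, consists of two points of a source colour and one point of a \textit{third colour}. It has a target colour and weight $1$. The three colours are distinct.
\end{itemize}
The other points are \textit{single}. If $\kappa_\alpha$ points have colour $\alpha$, the \textit{load} $L_\alpha$ is $\kappa_\alpha y+h$, minus the weights of the groups with source $\alpha$, plus the weights of the groups with target $\alpha$. Thus $\sum L_\alpha=he$.
\end{Definition}

Fix a colour $\alpha$. To the points of colour $\alpha$ add two auxiliary points for each twisted triple with target $\alpha$, and one for each twisted triple with third colour $\alpha$. Let $\kappa'$ be the total number. We distribute these points, without splitting clusters, among \textit{cells} indexed by $l\in\mathbb{Z}/a$. We also assign to a cell each \textit{incoming} cluster, that is each cluster with target $\alpha$. Let $k_l$ be the number of points in cell $l$, not counting incoming clusters, and let $b_l$ be $F(k_l)-k_l$ minus the weights of the clusters formed by these points. Put $k_l'=k_l$ if $b_l>0$ and $k_l'=0$ otherwise. The distribution is \textit{good} if for all $l$
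\begin{equation}\label{eq:cell}
k_l+k_{l-1}'+\sum k\leq a,\qquad\kappa'-k_l+b_{l-1}+\sum F(k)\leq F(a-k_l),
\end{equation}
where the sums run over the sizes $k$ of the incoming clusters in cell $l$.

\begin{Lemma}\label{plan}
Assume that each colour $\alpha$ of a plan has a good distribution, and that there are at least $(c+1)a+\max\{0,L_\alpha-M\}$ single points of colour different from $\alpha$. Then $h$ general tangent spaces of $X$ span a space of dimension at least $\sum_\alpha\min\{M,L_\alpha\}$.
\end{Lemma}
\begin{proof}
A single point of colour $\alpha$ is placed at $w_\alpha\otimes x$ with $x\in Y$ general. A cluster with source $\alpha$ and target $\beta$ is placed at $(w_\alpha+\tau\lambda_iw_\beta)\otimes z\otimes q_i$, with distinct $\lambda_i$ and a common $z\in\PP^n$. As $\tau\to0$ the source slice receives the sum of the spaces $T_{z\otimes q_i}Y$. The target slice receives $z$ tensored with the block of the $q_i$, since each mixed product lies in two tangent spaces. The other slices receive the points $z\otimes q_i$.

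For a twisted triple take a general twisted cubic $C\subset Y=(\PP^n)^3$ of multidegree $(1,1,1)$ and three general points $x_1,x_2,x_3$ on it. Any two of them are general in $Y$. If the source, the target and the third colour are $\alpha,\beta,\beta'$ we use the points
$$(w_\alpha+\tau w_\beta)\otimes x_1,\qquad w_\alpha\otimes x_2,\qquad w_{\beta'}\otimes x_3.$$
Write $x_3=t_1+t_2$ with $t_i\in T_{x_i}C$. The limit contains $w_\beta\otimes t_1$, and $x_1,x_2,x_3,t_1$ span $\langle C\rangle$. Hence slice $\alpha$ receives $T_{x_1}Y+T_{x_2}Y$, which absorbs $x_3$. Slice $\beta$ receives $\langle C\rangle\subset T_{x_1}Y+T_{x_2}Y$. Slice $\beta'$ receives $T_{x_3}Y+\langle C\rangle\subset T_{x_3}Y+T_{x_1}Y$. The others receive $x_1,x_2,x_3$. The auxiliary points account for the additional tangent spaces in these two inclusions.

Now fix a slice $\alpha$. We claim that the tangent spaces at the $\kappa'$ points and the incoming blocks have no relations other than those given by the mixed products within each cluster of colour $\alpha$. Let $(z_l)_{l\in\mathbb{Z}/a}$ be a basis of $\CC^a$, and move the incoming clusters of cell $l$ to $z=z_l$. Move the points of cell $l$ to $(z_l+\tau\mu_iz_{l+1})\otimes q_i$, where two of the $\mu_i$ coincide exactly when the points are in the same cluster. In the limit $z_l\otimes\langle Q\rangle$ receives $k_l$ tangent spaces of $Q$, the other $\kappa'-k_l$ points $q_i$, $b_{l-1}$ mixed products from cell $l-1$, and the incoming blocks of cell $l$. By the first inequality in \eqref{eq:cell} the blocks involved are independent modulo the tangent spaces. The remaining $q_i$ are general, and by the second inequality there is room for them. Summing over $l$ we get the claim.

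We still have to add the simple points coming from the other groups and from the single points of the other colours. We add the groups first. By hypothesis, before each of them the span has codimension greater than $(c+1)a$ in $V_Y$. Since $a$ general spaces $z\otimes\langle Q\rangle$ span $V_Y$, each of them has dimension at least three modulo such a span. So the points of a cluster are independent modulo it. If $c=2$ the codimension exceeds $y+1$, so the projection of $Y$ from the span is not a linear space and does not contain its general secant line. Hence the image of $C$ is not a line, and $x_1,x_2,x_3$ are independent modulo the span. Finally the single points are general, so the slice has dimension at least $\min\{M,L_\alpha\}$.
\end{proof}

Suppose that a colour has at most $a$ clusters and at most $a$ incoming clusters. In the \textit{standard distribution} we put at most one of each in every cell, and add the other points one by one to the emptiest cell. Let $K$ be the maximum of $\lceil\kappa'/a\rceil$ and of the sizes of the clusters of this colour. Let $k$ be the largest size of an incoming cluster, or $0$ if there is none. Then $k_l\leq K$ for all $l$. Since $F(a-K)-F(K)+2K=F(a)-cnK$, the standard distribution is good if
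\begin{equation}\label{eq:std}
2K+k\leq a\qquad\text{and}\qquad\kappa'+cnK+F(k)\leq F(a).
\end{equation}

\begin{Proposition}\label{four}
The varieties $SV^n_{1,1,2}$ for $n\geq3$, and $SV^n_{1,1,1,1}$ for $n\geq2$, are not defective.
\end{Proposition}
\begin{proof}
For each critical $h$ we need a plan as in Lemma \ref{plan} whose loads are either all at most $M$ or all at least $M$.

First let $a\geq14$. Set $\omega=M-h$ and $\lambda=M/e$. For $\alpha<a$ define
$$\kappa_1+\dots+\kappa_\alpha=\lceil\alpha\omega/y\rceil,\qquad\delta_\alpha=y\lceil\alpha\omega/y\rceil-\alpha\omega\in[0,y-1],$$
and give the remaining points colour $a$. Since $|\omega-\lambda y|<1$ we have $|\kappa_\alpha-\lambda|<1$ for $\alpha<a$, and $\lambda-4<\kappa_a<\lambda+2$. We form groups of total weight $\delta_\alpha$ with source $\alpha$ and target $\alpha+1$. We use clusters of size three, at most two clusters of size two and, if $c=2$, at most one twisted triple, with third colour $\alpha+2$ modulo $a$. Then $L_\alpha=M$ for $\alpha<a$ and $L_a=M+he-N$.

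Each colour has at most $a$ clusters and at most $2a$ points in groups, while $\lambda\geq2a+1+7c$. So outside any given colour there are at least $7c(a-2)\geq(c+1)a+e$ single points. It remains to verify \eqref{eq:std} with $k=3$.

If $c=1$ then $\kappa'\leq\frac16a(a+2)+2$ and $K\leq\frac a6+\frac32$, and \eqref{eq:std} follows from $a^2\geq7a+39$. If $c=2$ then $\kappa'\leq\lambda+5\leq\frac14a(a+1)+5$ and $nK\leq\kappa'+a-1$. For $a\geq17$, \eqref{eq:std} follows from $a^2\geq11a+88$. For $a=14,15,16$ it follows from $\kappa'\leq56,64,72$ and $K\leq4,5,5$.

Now let $a\leq13$. We colour the points as evenly as possible. The colours with $\lceil h/a\rceil$ points are called heavy and the others light. We take $p_2$ clusters of size two and $p_3$ of size three, with heavy sources and light targets. For each size we spread both the sources and the targets as evenly as possible. Table \ref{tab:four} lists $h:(p_2,p_3)$, and in each case all the loads lie on the same side of $M$. A dash means that no group is needed. In this case Lemma \ref{slices} applies, since $\eta(Y)=\lfloor M/f\rfloor$ by \cite{Li85} and \cite{Ab10}; see Theorem \ref{known}.

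\begin{table}[ht]
\begin{tabular}{c|ll|ll}
$n$ & \multicolumn{2}{c|}{$(1,1,2)$} & \multicolumn{2}{c}{$(1,1,1,1)$}\\ \hline
2 & & & $9:-$ & \\
3 & $16:-$ & & $19:-$ & $20:-$\\
4 & $28:(3,0)$ & $29:(6,0)$ & $36:(4,0)$ & $37:(6,0)$\\
5 & $47:(5,0)$ & $48:-$ & $61:(5,0)$ & $62:(8,0)$\\
6 & $72:(4,4)$ & $73:(0,4)$ & \multicolumn{2}{c}{see the proof}\\
7 & $104:-$ & $105:(7,0)$ & $141:(20,0)$ & $142:(14,0)$\\
8 & $145:(0,4)$ & $146:(0,7)$ & $198:-$ & $199:(8,0)$\\
9 & $196:(0,12)$ & $197:(0,12)$ & $270:-$ & $271:-$\\
10 & $257:(0,16)$ & $258:(0,18)$ & $357:(40,0)$ & $358:(35,0)$\\
11 & $330:(0,24)$ & $331:(0,20)$ & $460:(40,0)$ & $461:(49,0)$\\
12 & $415:-$ & $416:-$ & $582:(0,10)$ & $583:(0,10)$
\end{tabular}
\caption{Plans in total degree four}\label{tab:four}
\end{table}

In the other entries the condition on single points holds, the smallest count being $13$ for $c=1$, $h=29$. Also \eqref{eq:std} holds, with three exceptions for which we give a good distribution directly.
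\begin{itemize}
\item[-] $c=1$, $h=29$, the light colour. Put one point and at most two incoming clusters in each cell. Then \eqref{eq:cell} is at worst $5\leq5$, $10\leq10$.
\item[-] $c=1$, $n=6$, the heavy colours. In the standard distribution the cells with three points are clusters. So $b_l\leq1$ and \eqref{eq:cell} holds.
\item[-] $c=2$, $n=4$, the light colours. Take $(k_l)=(2,1,2,1,1)$ and put the incoming clusters, at most two, in the last cell.
\end{itemize}

Finally let $c=2$, $n=6$. Since $N=96e+1$ it is enough to treat $h=96$. There are five heavy colours $1,\dots,5$, for which $\kappa_\alpha y+h=M+5$, and two light colours $6,7$, for which $\kappa_\alpha y+h=M-13$. Take twisted triples from $1$ to $6$, from $2$ to $7$ and from $3$ to $4$, with third colours $2,3,1$. Take $2,2,2,3,3$ clusters of size two with sources $1,\dots,5$, sending six to each light colour. All the loads are at most $M$, and $63$ points are single. Each colour has $\kappa'\leq16$, and the light ones have $\kappa'=15$. So we may take all $k_l$ equal to $2$, except for at most two non-adjacent cells with $k_l=3$, and put the incoming clusters in distinct cells with $k_l=2$. The second inequality in \eqref{eq:cell} is then at worst $15\leq16$ for $k_l=3$ and $23\leq25$ for $k_l=2$, and the first is at worst $7\leq7$.
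\end{proof}

\section{The classification}\label{sec:class}
We collect the known cases on which we rely.

\begin{thm}\label{known}
\begin{enumerate}[{\rm(i)}]
\item \cite{AH95} For $d\geq3$, $SV^n_d$ is $h$-defective only for $(n,d,h)=(2,4,5)$, $(3,4,9)$, $(4,3,7)$, $(4,4,14)$.
\item \cite{Li85} $SV^n_{1,1,1}$ is $h$-defective only for $(n,h)=(2,4)$.
\item \cite{Ab10}, \cite{GO22} $SV^n_{1,2}$, and $SV^n_{d_1,d_2}$ with $d_1\geq3$, are not defective.
\item \cite{LP13} For $r\geq3$, $SV^1_{d_1,\dots,d_r}$ is defective exactly in multidegrees $(1,1,2k)$, $(2,2,2)$ and $(1,1,1,1)$.
\item \cite[Tables 2, 3 and 6 of the arXiv version]{LMR22} Apart from the bidegrees $(1,1)$ and $(2,2)$, $SV^n_{d_1,d_2}$ is not defective for $n=2,3,4$ and $d_1+d_2\leq23,8,5$ respectively. Apart from $(1,1,1)$ and $(1,1,2)$, $SV^2_{d_1,d_2,d_3}$ is not defective for $d_1+d_2+d_3\leq9$.
\end{enumerate}
\end{thm}

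\begin{thm}\label{class}
For $n\geq2$ and $r\geq3$ the only defective varieties $SV^n_{d_1,\dots,d_r}$ are $SV^2_{1,1,1}$ and $SV^2_{1,1,2}$.
\end{thm}
\begin{proof}
These two are respectively $4$-defective \cite{St83} and $8$-defective \cite{CGG05}. For the converse we argue by induction on $\sum d_i$. By Theorem \ref{known} and Propositions \ref{four} and \ref{222} we may assume that $\sum d_i\geq5$, that the multidegree is not $(2,2,2)$, and that $\sum d_i\geq10$ if $(n,r)=(2,3)$. We have three general criteria:
\begin{itemize}
\item[(A)] remove a factor of degree two and apply Theorem \ref{products}(i);
\item[(B)] remove two factors of degree one and apply Theorem \ref{products}(ii) or (iii);
\item[(C)] apply Proposition \ref{cubic} to the first factor of degree at least three.
\end{itemize}
Whenever we use them, the required non defectiveness holds by induction or by Theorem \ref{known}. In the ranges below the numerical hypotheses improve as the degrees, $n$ or $r$ grow, so they need only be checked in the smallest cases. We write $1^k$ for $k$ entries equal to $1$.

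\smallskip
\textit{Three factors.} Let $d\geq3$.
\begin{itemize}
\item[-] For $(1,1,d)$, (B) applies if $n=2$, $d\geq9$; $n=3$, $d\geq7$; $n=4$, $d\geq5$; $n\geq5$, $d\geq4$; or $n\geq8$.
\item[-] For $(1,2,2)$, (A) applies if $n\geq13$.
\item[-] For $(1,2,d)$, (C) applies if $n=2$, $d\geq14$; $n=3$, $d\geq6$; $n=4$, $d\geq5$; $n\geq5$, $d\geq4$; or $n\geq7$. Criterion (A) covers the other cases with $n\leq4$, except $n=d=3$.
\item[-] For $(2,2,d)$, (C) applies unless $(n,d)=(2,6),(3,3)$, which are covered by (A).
\item[-] If $d_2\geq3$, (C) applies except for $(1,3,3)$ with $n=3$.
\end{itemize}

\textit{At least four factors, one of degree two.} Criterion (A) applies except for $(1^3,2)$, for $(1,1,2,2)$ and $(1^4,2)$ with $n\leq3$, and for $(1,1,2,3)$ with $n=2$. For $(1^3,2)$, (B) applies if $n\geq8$.

\smallskip
\textit{At least four factors, none of degree two.} If $d_2\geq3$ then (C) applies. For $(1^3,d)$, (C) applies if $n=3$, $d\geq7$; $n=4$, $d\geq5$; $n\geq5$, $d\geq4$; or $n\geq8$. Criterion (B) covers the other cases of $(1^3,d)$ with $n=3,4$, except $n=d=3$. To all the other multidegrees (B) applies, except for $(1^5)$ with $n\leq7$ and for $(1^4,3)$, $(1^4,4)$, $(1^6)$, $(1^7)$ with $n=2$.

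\smallskip
Every remaining variety has the form $X=\PP^n\times W$. If $\kappa=N(W)/e(X)$ is an integer and $\kappa\leq\eta(W)$ then $X$ is not defective by Lemma \ref{slices}. This settles
\begin{align*}
n=2:&\quad(1^3,d)\text{ for all }d\geq2,\ (1,1,2,2),\ (1,1,2,3);\\
n=3:&\quad(1,1,3),\ (1,1,4),\ (1,2,2),\ (1,2,3),\ (1,3,3),\ (1^5),\ (1^4,2);\\
n=5:&\quad(1,1,3),\ (1^3,2),\ (1^3,3);\\
n=8:&\quad(1,2,2).
\end{align*}
The inequality $\kappa\leq\eta(W)$ follows from Lemma \ref{BC} if $r=3$, from Lemma \ref{slices} if $W=SV^2_{1,1,2}$, and from the induction hypothesis otherwise.

The other cases are in Table \ref{tab:steps}. Each line is an application of Proposition \ref{step} to $Y\times Q_m$. Here $Y$ is obtained from $SV^n_{d_1,\dots,d_r}$ by removing two factors of degree one in case (S), and one factor of degree two in case (V). A line with $m<n$ provides the value of $t$ for the next line. The other values of $t$ are justified by \eqref{eq:slices}. In case (S) we apply it twice, to the two factors of $Q_{m-1}$. In case (V) we apply it to the first factor of $X_0$, and use Lemma \ref{BC} for the product of the others; for $m=1$ we simply have $t=\eta(Y)$.

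For $Y=SV^4_3$, $SV^4_4$ and $SV^2_{1,1,1}$ we have $(\eta,\gamma)=(6,8)$, $(13,15)$ and $(3,5)$. For $Y=SV^n_{1,3}$ we use Lemma \ref{BC}. All the other $Y$ are not defective. In each line conditions (a), (b), (c) follow by substitution, with $s=h-t$. The last column is the value of $\kappa$ for the larger $h$. For $(1^5)$ with $n=2$ we have $N=22e+1$, so $h=22$ is enough.
\end{proof}

{\small
\begin{longtable}{c|c|c|c|c|c|c|c|c|c}
multidegree & $n$ & $m$ & $M$ & $y$ & $\gamma$ & $t$ & $\sigma$ & $h$ & $\kappa$\\ \hline
\endhead
\multicolumn{10}{c}{Case (S), $u=2m$}\\ \hline
$(1,1,3)$ & 4 & 3 & 35 & 4 & 8 & 33 & 18 & 50 & 3\\
 & 4 & 4 & 35 & 4 & 8 & 50 & 10 & 67, 68 & 2\\
 & 6 & 5 & 84 & 6 & 12 & 140 & 0 & 177 & 4\\
 & 6 & 6 & 84 & 6 & 12 & 177 & 15 & 216, 217 & 4\\
 & 7 & 7 & 120 & 7 & 15 & 294 & 0 & 349, 350 & 4\\
$(1,1,4)$ & 4 & 4 & 70 & 4 & 15 & 100 & 20 & 134, 135 & 4\\
$(1,1,5)$ & 3 & 3 & 56 & 3 & 14 & 63 & 0 & 89, 90 & 4\\
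$(1,1,6)$ & 3 & 3 & 84 & 3 & 21 & 93 & 12 & 134, 135 & 6\\
$(1,1,8)$ & 2 & 2 & 45 & 2 & 15 & 36 & 0 & 57, 58 & 5\\
$(1^3,2)$ & 3 & 3 & 40 & 6 & 6 & 32 & 8 & 49, 50 & 3\\
 & 4 & 4 & 75 & 8 & 9 & 80 & 0 & 110, 111 & 4\\
 & 6 & 6 & 196 & 12 & 16 & 306 & 18 & 384, 385 & 7\\
 & 7 & 6 & 288 & 14 & 20 & 414 & 18 & 522 & 9\\
 & 7 & 7 & 288 & 14 & 20 & 522 & 18 & 635, 636 & 8\\
$(1^3,3)$ & 3 & 3 & 80 & 6 & 14 & 64 & 16 & 98, 99 & 5\\
 & 6 & 6 & 588 & 12 & 51 & 918 & 54 & 1152, 1153 & 19\\
 & 7 & 7 & 960 & 14 & 71 & 1736 & 168 & 2118, 2119 & 26\\
$(1^5)$ & 2 & 2 & 27 & 6 & 5 & 12 & 0 & 22 & 2\\
 & 4 & 4 & 125 & 12 & 10 & 104 & 24 & 148, 149 & 5\\
 & 5 & 5 & 216 & 15 & 14 & 225 & 0 & 299, 300 & 7\\
 & 6 & 6 & 343 & 18 & 19 & 425 & 23 & 542, 543 & 10\\
 & 7 & 7 & 512 & 21 & 24 & 735 & 98 & 910, 911 & 12\\
$(1^4,3)$ & 2 & 2 & 90 & 6 & 13 & 40 & 0 & 73, 74 & 7\\
$(1^4,4)$ & 2 & 2 & 135 & 6 & 20 & 60 & 0 & 110, 111 & 11\\
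$(1^6)$ & 2 & 2 & 81 & 8 & 9 & 28 & 16 & 56, 57 & 6\\
$(1^7)$ & 2 & 2 & 243 & 10 & 23 & 74 & 10 & 145, 146 & 15\\ \hline
\multicolumn{10}{c}{Case (V), $u=m$}\\ \hline
$(1,2,2)$ & 4 & 3 & 75 & 8 & 9 & 40 & 10 & 62 & 6\\
 & 4 & 4 & 75 & 8 & 9 & 62 & 6 & 86, 87 & 5\\
 & 5 & 5 & 126 & 10 & 12 & 126 & 0 & 165, 166 & 7\\
 & 6 & 5 & 196 & 12 & 16 & 170 & 50 & 228 & 10\\
 & 6 & 6 & 196 & 12 & 16 & 228 & 12 & 288, 289 & 9\\
 & 7 & 7 & 288 & 14 & 20 & 384 & 0 & 471, 472 & 11\\
 & 9 & 8 & 550 & 18 & 29 & 760 & 40 & 916 & 18\\
 & 9 & 9 & 550 & 18 & 29 & 916 & 18 & 1080, 1081 & 17\\
 & 10 & 10 & 726 & 20 & 35 & 1331 & 0 & 1545, 1546 & 20\\
 & 11 & 11 & 936 & 22 & 41 & 1872 & 0 & 2147, 2148 & 23\\
 & 12 & 12 & 1183 & 24 & 48 & 2561 & 78 & 2909, 2910 & 27\\
$(1,2,3)$ & 5 & 5 & 336 & 10 & 35 & 336 & 0 & 441 & 18\\
 & 6 & 6 & 588 & 12 & 51 & 686 & 0 & 866, 867 & 26\\
$(1,1,2,2)$ & 3 & 3 & 160 & 9 & 16 & 80 & 0 & 123, 124 & 11\\
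$(1^4,2)$ & 2 & 1 & 81 & 8 & 9 & 9 & 0 & 24 & 8\\
 & 2 & 2 & 81 & 8 & 9 & 24 & 3 & 44, 45 & 7\\
\caption{The remaining applications of Proposition \ref{step}}\label{tab:steps}
\end{longtable}}

\subsection{Identifiability}
By \cite[Theorem 1.5]{MM24} an irreducible non-degenerate variety $X$ with non-degenerate Gauss map is $h$-identifiable, provided that $(h+1)e(X)\leq N(X)$ and $X$ is not $(h+1)$-defective.

\begin{Corollary}\label{ident}
Let $r\geq3$ and assume that $X=SV^n_{d_1,\dots,d_r}$ is not one of the exceptions in Theorem \ref{main}. Then a general point of $\PP(V)$ has rank $\lceil N(X)/(rn+1)\rceil$, and $X$ is $h$-identifiable whenever $(h+1)(rn+1)\leq N(X)$.
\end{Corollary}
\begin{proof}
The variety $X$ is not defective by Theorems \ref{known}(iv) and \ref{class}. It is smooth and not linear, so its Gauss map is non-degenerate and \cite[Theorem 1.5]{MM24} applies.
\end{proof}

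\end{document}
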